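\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\fin}{\mathrm{fin}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Most norm form equations have only trivial solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\theta$ be a root of a monic integer polynomial $f$ of degree $n$ with Galois group $S_n$. Schmidt proved that the equation $\Nm(x_0+x_1\theta+\cdots+x_k\theta^k)=\pm1$ has finitely many integer solutions when $k\le n-2$. We determine these solutions for most $f$ when $k\le(1/4-\varepsilon)n$. If the polynomials $f$ are ordered by height, then outside a proportion that is exponentially small in $n$, the only solutions are $(\pm1,0,\ldots,0)$. The result extends to $S$-units and to arbitrary subspaces of polynomials in $\theta$. In particular, most monic Thue--Mahler equations of degree $n$ have no nontrivial solution in any number field of degree at most $(1/4-\varepsilon)n$.

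We also show that a positive proportion of the equations have only trivial solutions for $k$ as large as $\lfloor n/2\rfloor-7$. The proofs combine a count of orbits of orthogonal groups with Skolem's method at the prime $2$.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Schmidt}, Schmidt determined which norm form equations have finitely many solutions. The basic example is attached to an irreducible polynomial
\[
f(x)=x^n+a_1x^{n-1}+\cdots+a_n\in\Z[x],
\]
a root $\theta$ of $f$, and an integer $k\ge1$. It is the equation
\begin{equation}\label{eq:norm}
\Nm_{\Q(\theta)/\Q}(x_0+x_1\theta+\cdots+x_k\theta^k)=\pm1,\qquad x_0,\ldots,x_k\in\Z.
\end{equation}
Equivalently, one asks for the integer polynomials $h$ of degree at most $k$ with $\Res(f,h)=\pm1$. For $k=1$ this is a Thue equation. Schmidt's criterion gives:

\begin{theorem}[\cite{Schmidt}]\label{thm:schmidt}
If $f$ has Galois group $S_n$ and $k\le n-2$, then \eqref{eq:norm} has finitely many solutions.
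\end{theorem}

Schlickewei \cite{Schl} extended the finiteness theory to right hand sides composed of primes from a fixed finite set. These proofs rest on the Subspace Theorem, and they do not say what the solutions are.

Here we let $f$ vary, ordering the monic integer polynomials of degree $n$ by the height
\[
H(f)=\max_i|a_i|^{1/i}.
\]
Equation \eqref{eq:norm} always has the \emph{trivial} solutions $(\pm1,0,\ldots,0)$, and we ask whether it usually has any others. Congruences alone cannot exclude them. The trivial solutions are smooth points, so there are nontrivial solutions over $\R$ and over every $\Z_p$.

Our main result is the following.

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$. When monic integer polynomials $f$ of degree $n$ are ordered by height, the lower density of those for which \eqref{eq:norm} has only trivial solutions, for every $k\le(1/4-\varepsilon)n$, tends to $1$ exponentially fast as $n\to\infty$.
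\end{theorem}

We prove a more precise statement, in which the variables may range over any subspace and the right hand side may involve many primes. If $S$ is a finite set of rational primes, an $S$-unit of a number field is an element that is a unit at every prime not above $S$.

\begin{theorem}\label{thm:general}
For every $\varepsilon\in(0,1/4)$ there are constants $c,C>0$ with the following property. Let $n\ge5$. Let $W\subset\Q[x]$ be a vector space of polynomials of degree less than $n$, and let $S$ be a set of primes, such that
\[
\dim W\le\Bigl(\frac14-\varepsilon\Bigr)n,\qquad \#S\le\frac{\varepsilon n}{2\log n}.
\]
Then, outside a set of upper density at most $Ce^{-cn}$, every monic $f\in\Z[x]$ of degree $n$ is irreducible, and every $h\in W$ for which $h(\theta)$ is an $S$-unit is constant.
\end{theorem}

Taking norms turns a solution of a Thue--Mahler equation over a field of degree $k$ into a polynomial $h$ of degree at most $k$. We can therefore treat all fields of small degree at once.

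\begin{corollary}\label{cor:thue}
Fix $\varepsilon>0$ and a finite set of primes $S$, and put $F(x,y)=y^nf(x/y)$. For a set of $f$ whose lower density tends to $1$ exponentially fast as $n\to\infty$, the following holds. If $K$ is any number field of degree at most $(1/4-\varepsilon)n$, and $a,b$ are $S$-integers of $K$ such that $F(a,b)$ is an $S$-unit, then $b=0$.
\end{corollary}

The uniformity in $W$ also shows that units cannot be sparse.

\begin{corollary}\label{cor:sparse}
There is an absolute constant $\kappa>0$ such that, for a set of $f$ whose lower density tends to $1$ exponentially fast as $n\to\infty$, every unit of $\Q(\theta)$ other than $\pm1$ has more than $\kappa n$ nonzero coordinates in the basis $1,\theta,\ldots,\theta^{n-1}$.
\end{corollary}

The earlier statistical results known to us concern two variables. Akhtari and Bhargava \cite{AB} showed that a positive proportion of Thue equations fail the integral Hasse principle, and recorded the conjecture that $100\%$ of Thue equations are insoluble. Faye \cite{Faye} recently proved this conjecture on average over the right hand side, over $\Q$ and over imaginary quadratic fields of class number one. Bhargava's theorem on hyperelliptic curves \cite{Bh} implies that most binary forms of large even degree do not represent $1$, and Swaminathan \cite{Sw} proved related results in odd degree. In more variables, Amoroso, Masser and Zannier \cite{AMZ} treat norm form equations in certain one-parameter families. We know of no earlier result that solves \eqref{eq:norm} for a positive proportion of all $f$ when $k\ge2$. An effective $abc$ inequality in bounded degree has recently been announced (see the discussion in \cite{Eff}). We use neither it nor any other bound for the heights of solutions.

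Our approach goes back to Skolem's $p$-adic method \cite{Sk}. If $f$ has $r_2$ pairs of complex roots, then that method requires $k$ plus the unit rank to be at most $n-1$, that is, $k\le r_2$. For a positive proportion of $f$, we come within a constant of this limit.

\begin{theorem}\label{thm:half}
Let $n\ge16$ and $1\le k\le\lfloor n/2\rfloor-7$. The set of monic $f\in\Z[x]$ of degree $n$ for which \eqref{eq:norm} has only trivial solutions has positive lower density.
\end{theorem}

We expect that, for fixed $n$, the density is exactly $1$ in the whole range of Theorem \ref{thm:schmidt}. We do not prove this.

To prove Theorem \ref{thm:general}, we carry over to tori the strategy that Poonen and Stoll \cite{PS} introduced for rational points on hyperelliptic curves. They combined Chabauty's method at $2$ with the equidistribution of Selmer elements proved by Bhargava and Gross \cite{BG}. Shankar and Wang \cite{SW} showed how to run that argument modulo a known subgroup, and Laga and Swaminathan \cite{LS} adapted it to symmetric squares. For us the known subgroup is $\Q^\times$. Given a nontrivial solution, we extract square roots modulo $\Q^\times$ for as long as possible. This produces a nontrivial class in a $2$-Selmer group of $\Q(\theta)$.

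In Section \ref{sec:param}, we represent such classes by self-adjoint operators on quadratic spaces. In Section \ref{sec:count}, we bound the number of classes whose $2$-adic component lies in a prescribed set. The orbits were counted for split spaces in \cite{BG,SW}, for ternary spaces in \cite{BHS}, and for unimodular lattices by Siad \cite{Siad1,Siad2}. Since we allow $S$-units and non-maximal orders, we need arbitrary rational quadratic spaces. We give a short proof of the required upper bound in that generality.

Section \ref{sec:local} contains the main new estimate. All $2$-power roots of all elements of an $m$-dimensional subspace occupy a fraction of only about $4^m2^{-n}$ of the $2$-adic square classes. The Selmer group typically has about $2^{n/2}$ elements, and this is the source of the constant $1/4$. We prove Theorem \ref{thm:general} and its consequences in Section \ref{sec:proof}, and Theorem \ref{thm:half} in Section \ref{sec:half}.

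\section{Orbit parameterization}\label{sec:param}

Throughout, $n\ge5$, and we put
\[
N=n(n+1)/2,\qquad \ell=\lfloor (n-1)/2\rfloor.
\]
Let $U$ be the affine space of monic polynomials of degree $n$, and let $U^\circ$ be the open subset where the discriminant $\Delta$ is nonzero. For a field $F$ of characteristic $0$ and $f\in U^\circ(F)$, write $L=L_f=F[x]/(f)$, and let $\theta$ be the image of $x$. The parameterization in this section is standard (see \cite{Wood,BG,SW}); we include the short proofs in the form that we need.

\subsection{Rational and geometric orbits}

For $\alpha\in L^\times$, define a symmetric bilinear form on $L$ by
\[
q_\alpha(a,b)=\Tr_{L/F}\bigl(\alpha ab/f'(\theta)\bigr).
\]
Its isometry class depends only on the square class of $\alpha$. Euler's formulas state that
\begin{equation}\label{eq:euler}
\Tr\bigl(\theta^j/f'(\theta)\bigr)=0\quad(0\le j\le n-2),\qquad \Tr\bigl(\theta^{n-1}/f'(\theta)\bigr)=1.
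\end{equation}
Hence, in the power basis,
\begin{equation}\label{eq:det}
\det q_\alpha=(-1)^{n(n-1)/2}\Nm(\alpha).
\end{equation}

Let $(A,\langle\ ,\ \rangle)$ be a nondegenerate quadratic space of dimension $n$ over $F$. Let $V$ be the $N$-dimensional space of self-adjoint operators on $A$. The groups $\OO=\OO(A)$ and $G=\SO(A)$ act on $V$ by $g\cdot T=gTg^{-1}$. Let $\pi:V\to U$ be the characteristic polynomial, and put $V_f=\pi^{-1}(f)$ and $V^\circ=\pi^{-1}(U^\circ)$.

\begin{proposition}\label{prop:orbits}
Let $f\in U^\circ(F)$. There is a bijection $T\mapsto\alpha(T)$ from the $\OO(F)$-orbits on $V_f(F)$ to the classes $\alpha\in L^\times/L^{\times2}$ with $q_\alpha\simeq A$. It is compatible with extension of $F$. The stabilizer of $T$ in $\OO(F)$ is $\mu_2(L)$. If $F$ is algebraically closed, then $G(F)$ is transitive on $V_f(F)$.
\end{proposition}

\begin{proof}
Let $\theta$ act on $A$ by $T$. Then $A$ is a free $L$-module of rank one; choose a generator $v$. There is a unique $\alpha\in L$ such that $\langle v,av\rangle=\Tr(\alpha a/f'(\theta))$ for all $a\in L$. Self-adjointness gives $\langle av,bv\rangle=q_\alpha(a,b)$, so $\alpha$ is invertible. Changing $v$ multiplies $\alpha$ by an arbitrary square.

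Thus $(A,T)$ is isomorphic to $(L,q_\alpha)$ with multiplication by $\theta$, which gives the bijection. The automorphisms of this pair are the multiplications by $c\in L$ with $c^2=1$. Over an algebraically closed field there is one square class, and some such $c$ has norm $-1$. This gives the last assertion.
\end{proof}

\subsection{Distinguished orbits}

Now let $F=\Q$. We call a class in $L^\times/L^{\times2}$ \emph{distinguished} if it is represented by an element of $\Q^\times$. The following criterion corresponds to those of \cite{BG} for odd $n$ and \cite{SW} for even $n$.

\begin{proposition}\label{prop:dist}
Let $T\in V(\Q)$ have irreducible characteristic polynomial. Suppose that $E\subset E'\subset A$ are subspaces of dimensions $\ell$ and $\ell+1$, with $TE\subset E'$ and $\langle E,E'\rangle=0$. If $n$ is even, suppose also that $\langle E',E'\rangle=0$. Then $\alpha(T)$ is distinguished.
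\end{proposition}

\begin{proof}
If $T^{i-1}v\in E$, then $T^iv\in E'$, so requiring $T^iv\in E$ imposes at most one further linear condition on $v$. Hence there is a nonzero $v$ with $v,Tv,\ldots,T^{\ell-1}v\in E$ and $T^\ell v\in E'$. It follows that $\langle v,T^jv\rangle=0$ for $0\le j\le2\ell-1$, and also for $j=2\ell$ when $n$ is even. In both cases this covers $0\le j\le n-2$.

As $L$ is a field, $v$ generates $A$. The corresponding $\alpha$ satisfies $\Tr(\alpha\theta^j/f'(\theta))=0$ for $0\le j\le n-2$. These equations define a line in $L$, and by \eqref{eq:euler} that line is $\Q$.
\end{proof}

\subsection{Connection to $S$-units}

For a place $v$ of $\Q$ and $f\in U^\circ(\Q_v)$, let $\cH_v(f)$ be the group of square classes of $(\Q_v[x]/(f))^\times$. Let $t_v(f)$ be the number of irreducible factors of $f$ over $\Q_v$. If $r_1$ and $2r_2$ denote the numbers of real and non-real roots, then $t_\infty=r_1+r_2$ and
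\begin{equation}\label{eq:sizes}
\#\cH_\infty(f)=2^{r_1},\qquad \#\cH_2(f)=2^{n+2t_2(f)},\qquad \#\cH_p(f)=4^{t_p(f)}\quad(p\text{ odd}).
\end{equation}
For odd $p$, a class in $\cH_p(f)$ is \emph{unramified} if it has even valuation in every field factor.

Let $S$ be a finite set of primes containing $2$, and let $f\in U(\Z)$ be irreducible. We write $\Sel_S(f)$ for the group of classes in $L^\times/L^{\times2}$ that are unramified at all primes outside $S$. We say that $f$ is \emph{generic} if its Galois group is $S_n$ and it is not a square modulo any odd prime.

\begin{lemma}\label{lem:odd}
Let $p$ be odd, and let $f\in U(\Z_p)$ be separable and not a square modulo $p$. Then some field factor of $L_f$ has odd ramification index. At most $2^{t_p(f)-1}$ unramified classes have a given norm in $\Q_p^\times/\Q_p^{\times2}$.
\end{lemma}

\begin{proof}
An irreducible factor of $f$ whose field has ramification index $e$ reduces to the $e$-th power of the characteristic polynomial of $\theta$ on the residue field. So the indices are not all even. In a factor with odd index, a nonsquare unit has nonsquare norm. The norm is therefore a nontrivial homomorphism on the group of unramified classes, which has order $2^{t_p(f)}$.
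\end{proof}

\begin{proposition}\label{prop:root}
Let $f$ be generic, let $2\in S$, and let $u\in L\setminus\Q$ be an $S$-unit. Then $u=c\gamma^{2^j}$ for some $c\in\Q^\times$, some $j\ge0$, and some $S$-unit $\gamma$ whose class in $\Sel_S(f)$ is not distinguished.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the group of $S$-units of $L$ modulo those of $\Q$. It is finitely generated. It is also torsion-free. Indeed, an irrational element of $L$ generates $L$, and if it had a rational power then $S_n$ would be solvable. So we may write $u=c\gamma^{2^j}$, with $\gamma$ not a square in $\Gamma$.

Suppose that $\gamma=b\beta^2$ with $b\in\Q^\times$ and $\beta\in L^\times$. For $p\notin S$, Lemma \ref{lem:odd} gives a prime above $p$ with odd ramification index. Taking valuations there shows that $v_p(b)$ is even. Thus $b=b_0b_1^2$ with $b_0$ a rational $S$-unit and $b_1\in\Q^\times$. Then $b_1\beta$ is an $S$-unit and $\gamma$ is a square in $\Gamma$, a contradiction.
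\end{proof}

\subsection{Integral orbits}

\begin{proposition}\label{prop:integral}
Let $p$ be odd, let $f\in U(\Z_p)$ satisfy $p^2\nmid\Delta(f)$, and let $\alpha\in\cH_p(f)$ be unramified. Then $(L,q_\alpha)$ contains a self-dual lattice. If $A=\Q_p^n$ has Gram matrix in $\mathrm{GL}_n(\Z_p)$, then every $T\in V_f(\Q_p)$ with $\alpha(T)=\alpha$ is $G(\Q_p)$-conjugate to an element of $V(\Z_p)$.
\end{proposition}

\begin{proof}
The order $\Z_p[\theta]$ is maximal, so $\alpha$ is represented by one of its units. By \eqref{eq:euler} and \eqref{eq:det}, this order is a $\theta$-stable self-dual lattice for $q_\alpha$. Hence $T$ preserves a self-dual lattice in $A$. For odd $p$, self-dual lattices are classified by rank and determinant, so an element of $\OO(\Q_p)$ carries this lattice to $\Z_p^n$. Composing with a reflection of $\Z_p^n$ if necessary, we may take this element in $G(\Q_p)$.
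\end{proof}

\section{Orbit counting}\label{sec:count}

Let $B=\{f\in U(\R):H(f)<1\}$. Let $df=da_1\cdots da_n$, and let $\mu_\infty=2^{-n}df$ and $\mu_p=df$ be the resulting probability measures on $B$ and $U(\Z_p)$. Put $f_X(x)=X^{-n}f(Xx)$, so that $H(f)<X$ if and only if $f_X\in B$. There are asymptotically $2^nX^N$ such integer polynomials. If we require $f_X$, and the images of $f$ in finitely many $U(\Z_p)$, to lie in sets with boundaries of measure $0$, then this count is multiplied by the product of their measures.

Let $f_0\in U^\circ(\Q_v)$. Every $f$ close to $f_0$ has a unique root in $L_{f_0}$ close to $\theta$, and this root depends continuously on $f$. It identifies $L_f$ with $L_{f_0}$, and hence $\cH_v(f)$ with $\cH_v(f_0)$. A family of subsets $\cZ(f)\subset\cH_v(f)$ is \emph{locally constant} if it is constant near each $f_0$ under these identifications. Note that the isometry class of $q_\alpha$ is locally constant in the same sense.

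The purpose of this section is to prove the following bound.

\begin{theorem}\label{thm:count}
Let $S$ be a finite set of primes containing $2$. Let $\Omega_\infty\subset B$ and $\Omega_2\subset U(\Z_2)$ be open sets of separable polynomials, with boundaries of measure $0$. Let $\cZ(f)\subset\cH_2(f)$ be a locally constant family on $\Omega_2$. Let $\cN(X)$ be the number of generic $f\in U(\Z)$ such that $f_X\in\Omega_\infty$, $f\in\Omega_2$, and some non-distinguished class in $\Sel_S(f)$ has image in $\cZ(f)$. Then
\[
\limsup_{X\to\infty}\frac{\cN(X)}{2^nX^N}\le 8\,(2n+2)^{\#S-1}\int_{\Omega_\infty}2^{-r_2(f)}\,d\mu_\infty\int_{\Omega_2}\frac{\#\cZ(f)}{2^{t_2(f)}}\,d\mu_2.
\]
\end{theorem}

\subsection{Outline of the proof}

We work adelically, in the spirit of Poonen's account \cite{Po} of \cite{BS}. In \S\ref{sec:cusp}, we fix a rational quadratic space $A$ and bound the number of non-distinguished orbits by an adelic volume. Proposition \ref{prop:dist} keeps these orbits out of the deepest part of the cusp, and a single pointwise inequality then justifies passing to the limit. In \S\ref{sec:weights}, we construct local test functions and compute their integrals. In \S\ref{sec:sieve}, a squarefree sieve reduces the problem to finitely many spaces $A$, and we sum over them.

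In \S\ref{sec:cusp} and \S\ref{sec:weights}, fix $A$, an invariant top form $\omega$ on $G$, and a translation-invariant top form $dT$ on $V$, all defined over $\Q$. They give measures on the local and adelic points. The quotient $V(\A)/V(\Q)$ has volume $1$, and $G(\Q)\backslash G(\A)$ has volume equal to the Tamagawa number, which is $2$ \cite{Weil}. Locally and adelically, we write
\[
I(T,\phi)=\int_G\phi(g\cdot T)\,dg.
\]

\subsection{Siegel sets and the cusp}\label{sec:cusp}

The following inequality takes the place of the inductive cusp estimates in \cite{BG,SW}. We write $z^+=\max(z,0)$.

\begin{lemma}\label{lem:ineq}
Let $y_1\ge\cdots\ge y_n$ be real numbers with $y_{n+1-i}=-y_i$. Suppose that
\begin{equation}\label{eq:gaps}
y_i-y_{i+1}\le\xi\quad(1\le i<n),\qquad y_\ell-y_{\ell+2}\le\xi.
\end{equation}
Then
\[
\sum_{\substack{i<j\\ i+j\le n+1}}(y_i-y_j-\xi)^+-\sum_{\substack{i<j\\ i+j\le n}}(y_i-y_j)\le-\frac{y_1}{n}.
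\]
\end{lemma}

\begin{proof}
Group the terms according to $i$. When $n$ is even, the index $i=\ell+1$ contributes $(y_{\ell+1}-y_{\ell+2}-\xi)^+=0$. All other terms have $i\le\ell$.

Fix $i\le\ell$ and put $b_j=\min(y_i-y_j,\xi)$ for $j>i$. These numbers are nonnegative and nondecreasing in $j$. The contribution of $i$ is
\[
(2y_i-\xi)^+-\sum_{j=i+1}^{n-i}b_j.
\]
Since $y_{j-1}-y_j\le b_j$, we have $y_i-y_s\le\sum_{j=i+1}^sb_j$ for every $s\ge i$. Using $\xi\ge y_\ell-y_{\ell+2}$ and $y_{\ell+2}=-y_{n-1-\ell}$, we obtain
\begin{align*}
(2y_i-\xi)^+&\le(y_i-y_{n-1-\ell})+(y_i-y_\ell)\\
&\le\sum_{j=i+1}^{n-1-\ell}b_j+\sum_{j=i+1}^{\ell}b_j
\ \le\ \sum_{j=i+1}^{n-1-\ell}b_j+\sum_{j=n+1-\ell}^{n-i}b_j.
\end{align*}
So the contribution of $i$ is at most $-b_{n-\ell}\le0$. For $i=1$ we have $b_{n-\ell}\ge\min(y_1,\xi)\ge y_1/n$, because $y_{n-\ell}\le0$ and $y_1\le n\xi$.
\end{proof}

Let $V^\natural$ be the set of $T\in V(\Q)$ such that $\pi(T)$ is irreducible and $\alpha(T)$ is not distinguished.

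\begin{proposition}\label{prop:volume}
Let $\phi=\phi_\infty\otimes\phi_\fin$ be a nonnegative compactly supported function on $V(\A)$, with $\phi_\infty$ continuous and $\phi_\fin$ locally constant. Put $\phi_X(T)=\phi_\infty(T_\infty/X)\phi_\fin(T_\fin)$. As $X\to\infty$, the number of $\OO(\Q)$-orbits in $V^\natural$ all of whose elements satisfy $I(T,\phi_X)\ge1$ is at most
\[
\Bigl(2\int_{V(\A)}\phi+o(1)\Bigr)X^N.
\]
\end{proposition}

\begin{proof}
For $X\ge1$, define a function on $G(\Q)\backslash G(\A)$ by
\[
\Phi_X(g)=X^{-N}\sum_{T\in V^\natural}\phi_X(g^{-1}\cdot T).
\]
If $G_T$ denotes the stabilizer, unfolding gives
\[
X^N\int\Phi_X(g)\,dg=\sum_{T\in G(\Q)\backslash V^\natural}\frac{I(T,\phi_X)}{\#G_T(\Q)}.
\]
The stabilizer of $T$ in $\OO(\Q)$ is $\{\pm1\}$, and $G(\Q)$ has index $2$ in $\OO(\Q)$. So the weights $1/\#G_T(\Q)$ within one $\OO(\Q)$-orbit add up to $1$. It therefore suffices to prove $\limsup\int\Phi_X\le2\int\phi$.

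For fixed $g$, extending the sum to all of $V(\Q)$ gives a Riemann sum. Since $G$ preserves $dT$, we get $\limsup\Phi_X(g)\le\int\phi$. By Fatou's lemma, it remains to dominate the functions $\Phi_X$ by one integrable function. In what follows, implied constants depend only on $A$ and $\phi$.

Let $r$ be the Witt index of $A$. Choose a basis $e_1,\ldots,e_n$ in which the pairs $(e_i,e_{n+1-i})$, for $i\le r$, are mutually orthogonal hyperbolic pairs, and the remaining vectors span their orthogonal complement. Consider the elements
\[
a=\mathrm{diag}(e^{y_1},\ldots,e^{y_n}),\qquad y_{n+1-i}=-y_i,\qquad y_i=0\quad(r<i\le n-r).
\]
By reduction theory \cite[Chapters 4 and 5]{PR}, $G(\A)=G(\Q)(\mathfrak S\times C_\fin)$, where $C_\fin$ is compact and $\mathfrak S\subset G(\R)$ is a Siegel set. Each element of $\mathfrak S$ lies in $aC_\infty$, with $C_\infty$ a fixed compact set and $a$ in the positive chamber. In Siegel coordinates, integrating out the bounded variables leaves the measure $O(\delta(y)\,dy_1\cdots dy_r)$, where
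\[
\delta(y)=\exp\Bigl(-\sum_{i<j,\ i+j\le n}(y_i-y_j)\Bigr).
\]
If $2r<n$, the chamber is $y_1\ge\cdots\ge y_n$. If $2r=n$, it is the union of this cone and its image under the exchange of $e_r$ and $e_{r+1}$. The two halves are treated identically, so we assume $y_1\ge\cdots\ge y_n$.

Let $g\in aC_\infty\times C_\fin$. Every $T$ contributing to $\Phi_X(g)$ lies in a fixed lattice, and its matrix entries satisfy $T_{ij}=O(Xe^{y_i-y_j})$. Hence there is a constant $c_0\ge0$ such that, with $\xi=\log X+c_0$,
\[
T_{ij}=0\quad\text{whenever}\quad y_j-y_i>\xi.
\]
We claim that \eqref{eq:gaps} holds if $\Phi_X(g)\ne0$. Let $E_i$ be the span of $e_1,\ldots,e_i$. If $y_i-y_{i+1}>\xi$, then $T$ preserves $E_i$, which contradicts irreducibility.

Next suppose that $y_\ell-y_{\ell+2}>\xi$. Then $TE_\ell\subset E_{\ell+1}$. Also $y_\ell>0$, so $r\ge\ell$ and $\langle E_\ell,E_{\ell+1}\rangle=0$. If $n$ is even, then $y_\ell-y_{\ell+1}\le\xi$ forces $2y_{\ell+1}=y_{\ell+1}-y_{\ell+2}>0$, so $E_{\ell+1}$ is totally isotropic. Proposition \ref{prop:dist} now contradicts $T\in V^\natural$. This proves the claim.

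The weights of the split torus on $V$ are the $y_i-y_j$ with $i+j\le n+1$. They sum to $0$, and the weight spaces are defined over $\Q$. Counting lattice points in each weight space gives
\[
\Phi_X(g)\ll X^{-N}\prod_{i+j\le n+1}\max(1,Xe^{y_i-y_j})
\ll\exp\Bigl(\sum_{i<j,\ i+j\le n+1}(y_i-y_j-\xi)^+\Bigr).
\]
By Lemma \ref{lem:ineq}, $\Phi_X(g)\delta(y)\ll e^{-y_1/n}$ uniformly in $X$. This is integrable over the chamber, on which $|y_i|\le y_1$ for all $i$.
\end{proof}

\subsection{Change of measure and local weights}\label{sec:weights}

We need the usual Jacobian formula (compare \cite{BS,BG,SW}).

\begin{lemma}\label{lem:jac}
The map $\pi:V^\circ\to U^\circ$ is smooth. There is $J\in\Q^\times$ such that, for every place $v$ and every local analytic section $\sigma$ of $\pi$ over $U^\circ(\Q_v)$, the map $(g,f)\mapsto g\cdot\sigma(f)$ is a local isomorphism under which the measure $dT$ pulls back to $|J|_v\,dg\,df$.
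\end{lemma}

\begin{proof}
Adding polynomials in $T$ to $T$ moves its eigenvalues independently, so $\pi$ is smooth on $V^\circ$. By Proposition \ref{prop:orbits}, its geometric fibres are $G$-orbits with finite stabilizers. Hence the ratio of $dT$ to $\omega\wedge df$ is a nowhere vanishing regular function on $V^\circ$. It is $G$-invariant, so it descends to a unit on $U^\circ$. Since $\Delta$ is irreducible, this unit is $J\Delta^b$ for some $J\in\Q^\times$ and $b\in\Z$. Scaling $T$ by $c$ multiplies both $dT$ and $df$ by $c^N$. Therefore $b=0$.
\end{proof}

\begin{proposition}\label{prop:weights}
Let $v$ be a place, let $\Omega\subset U^\circ(\Q_v)$ be open, and let $K\subset\Omega$ be compact. Let $\cZ$ be a locally constant family on $\Omega$, and put $\cZ^A(f)=\{\alpha\in\cZ(f):q_\alpha\simeq A\otimes\Q_v\}$. There is a continuous compactly supported function $\phi_v\ge0$ on $V(\Q_v)$, locally constant if $v$ is finite, such that
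\begin{itemize}
\item[{\rm(a)}] $I(T,\phi_v)\ge1$ whenever $\pi(T)\in K$ and $\alpha(T)\in\cZ(\pi(T))$;
\item[{\rm(b)}] $\displaystyle\int\phi_v\,dT\le2|J|_v\int_\Omega\#\cZ^A(f)\,2^{-t_v(f)}\,df$.
\end{itemize}
\end{proposition}

\begin{proof}
Cover $K$ by finitely many open sets $\Omega_i\subset\Omega$ on which $\cZ^A$ and $t_v$ are constant. By Proposition \ref{prop:orbits} and Lemma \ref{lem:jac}, we may take them so small that each $\alpha\in\cZ^A$ is the class of an analytic section $\sigma_{i,\alpha}:\Omega_i\to V(\Q_v)$. Choose functions $\chi_i\ge0$, compactly supported in $\Omega_i$, whose sum is at most $1$ everywhere and equals $1$ on $K$. Choose a compactly supported $\beta\ge0$ on $G(\Q_v)$ with integral $1$. We take these functions continuous, and locally constant if $v$ is finite.

For a section $\sigma$ over $\Omega_i$, put
\[
\phi_\sigma(T)=\chi_i(\pi(T))\sum_{\substack{g\in G(\Q_v)\\ g\cdot\sigma(\pi(T))=T}}\beta(g).
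\]
This is the pushforward of $\beta\otimes\chi_i$ under the local isomorphism of Lemma \ref{lem:jac}. It has the required regularity, and
\[
\int\phi_\sigma\,dT=|J|_v\int\chi_i\,df,\qquad
I(T,\phi_\sigma)=\chi_i(f)\,\#\{g\in G(\Q_v):g\cdot\sigma(f)=T\},
\]
where $f=\pi(T)$.

Let $\rho\in\OO(\Q_v)$ be a reflection. If $\alpha(T)=\alpha$, the cardinalities above for $\sigma_{i,\alpha}$ and $\rho\cdot\sigma_{i,\alpha}$ add up to the order $2^{t_v(f)}$ of the stabilizer in $\OO(\Q_v)$. Hence
\[
\phi_v=\sum_i\sum_{\alpha}2^{-t_v}\bigl(\phi_{\sigma_{i,\alpha}}+\phi_{\rho\cdot\sigma_{i,\alpha}}\bigr)
\]
satisfies (a) and (b).
\end{proof}

\begin{lemma}\label{lem:factors}
For every prime $p$, we have $\int_{U(\Z_p)}2^{t_p(f)}\,d\mu_p\le n+1$.
\end{lemma}

\begin{proof}
For separable $f$, the integrand is the number of monic divisors of $f$ in $\Z_p[x]$. Multiplication of monic polynomials $f_1,f_2$ of degrees $d$ and $n-d$ has Jacobian $\pm\Res(f_1,f_2)$. So the average number of monic divisors of degree $d$ is $\int|\Res(f_1,f_2)|_p\,df_1\,df_2\le1$. Now sum over $0\le d\le n$.
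\end{proof}

\subsection{Sieving and summing over quadratic spaces}\label{sec:sieve}

Bhargava, Shankar and Wang \cite[Theorem 1.5]{BSW} proved that the number of $f\in U(\Z)$ with $H(f)<X$ such that $p^2\mid\Delta(f)$ for some prime $p>M$ is
\[
O_{n,\epsilon}\bigl(X^{N+\epsilon}/M+X^{N-1/5+\epsilon}\bigr).
\]
For one prime $p$, the condition $p^2\mid\Delta(f)$ has density $O(p^{-2})$ \cite[\S1]{BSW}.

\begin{proposition}\label{prop:tail}
The set of $f$ such that $p^2\mid\Delta(f)$ for some prime $p>Y$ has upper density $O_n(1/Y)$. If $\Omega_\infty$ and $\Omega_2$ are as in Theorem \ref{thm:count}, then the number of non-generic $f\in U(\Z)$ with $f_X\in\Omega_\infty$ and $f\in\Omega_2$ is at most
\[
\Bigl(\mu_\infty(\Omega_\infty)\,\mu_2(\Omega_2)\sum_{p\ge3}p^{-n/2}+o(1)\Bigr)2^nX^N.
\]
\end{proposition}

\begin{proof}
Apply the quoted estimate with $M=X^{1/2}$. Each prime $p\le X^{1/2}$ contributes $O_n(X^N/p^2)$, by counting in residue classes modulo $p^2$. This proves the first assertion.

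By Hilbert's irreducibility theorem, the Galois group is $S_n$ outside a set of density $0$. The squares modulo $p$ have density at most $p^{-n/2}$. They satisfy $p^2\mid\Delta(f)$, so the first assertion allows us to sum these densities over all odd $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
We first specify local data at every place. Put $\cZ_2=\cZ$ and $\cZ_\infty=\cH_\infty$. For odd $p\in S$, let $\Omega_p$ consist of all separable elements of $U(\Z_p)$, and put $\cZ_p=\cH_p$. For $p\notin S$, let $\Omega_p$ consist of the separable elements that are not squares modulo $p$, and let $\cZ_p$ be the family of unramified classes. Every $f$ counted by $\cN(X)$ lies in every $\Omega_p$.

Let $\eta>0$. By Proposition \ref{prop:tail}, we can choose a finite set of primes $\Sigma\supset S$, and then compact sets $K_v\subset\Omega_v$ for $v\in\Sigma\cup\{\infty\}$, such that all but $(\eta+o(1))2^nX^N$ of the polynomials counted by $\cN(X)$ satisfy
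\begin{equation}\label{eq:trunc}
f_X\in K_\infty,\qquad f\in K_p\quad(p\in\Sigma),\qquad p^2\nmid\Delta(f)\quad(p\notin\Sigma).
\end{equation}
For $p\notin\Sigma$, let $K_p\subset\Omega_p$ be the compact set defined by $p^2\nmid\Delta(f)$.

Suppose that $f$ satisfies \eqref{eq:trunc} and that $\alpha\in\Sel_S(f)$. By Proposition \ref{prop:integral}, $q_\alpha$ has a self-dual lattice at each $p\notin\Sigma$. By \eqref{eq:det}, its determinant lies in the subgroup $\mathcal D\subset\Q^\times/\Q^{\times2}$ generated by $-1$ and $S$. Let $\mathcal A$ be the set of isometry classes of $n$-dimensional spaces with these two properties. By the Hasse--Minkowski theorem, a member of $\mathcal A$ is determined by its determinant and its completions at $\Sigma\cup\{\infty\}$. In particular, $\mathcal A$ is finite.

For $A\in\mathcal A$, let $\cN_A(X)$ count the pairs $(f,\alpha)$ in which $f$ is generic and satisfies \eqref{eq:trunc}, and $\alpha\in\Sel_S(f)$ is non-distinguished, has image in $\cZ(f)$, and satisfies $q_\alpha\simeq A$. Put
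\[
m_v(A)=2\int_{\Omega_v}\#\cZ_v^A(f)\,2^{-t_v(f)}\,d\mu_v.
\]
Fix a basis of $A$. Choose a finite set $\Sigma_A\supset\Sigma$ outside which the Gram matrix is unimodular, $J$ is a unit, and $V(\Z_p)$ has volume $1$. Since $G$ is semisimple, the product $\prod_p\operatorname{vol}G(\Z_p)$ converges absolutely. So we may also assume that
\[
c_A:=\prod_{p\notin\Sigma_A}\operatorname{vol}(G(\Z_p))^{-1}\le1+\eta.
\]
For $v\in\Sigma_A\cup\{\infty\}$, take $\phi_v$ from Proposition \ref{prop:weights}. For the other primes, let $\phi_p$ be the characteristic function of $V(\Z_p)$. Put $\phi=c_A\prod_v\phi_v$.

Distinct pairs counted by $\cN_A(X)$ give distinct $\OO(\Q)$-orbits in $V^\natural$. By Propositions \ref{prop:integral} and \ref{prop:weights}(a), we have $I(T,\phi_X)\ge1$ on these orbits. Proposition \ref{prop:volume} and the product formula for $J$ give
\begin{equation}\label{eq:oneA}
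\limsup_{X\to\infty}\frac{\cN_A(X)}{2^nX^N}\le2(1+\eta)\prod_{v\in\Sigma_A\cup\{\infty\}}m_v(A).
\end{equation}

For $d\in\Q_v^\times/\Q_v^{\times2}$, let $m_v[d]$ be the sum of $m_v$ over the isometry classes of spaces over $\Q_v$ with determinant $d$. By \eqref{eq:det} and Lemma \ref{lem:odd}, we have $m_p[d]\le1$ for $p\notin S$. In particular, we may replace $\Sigma_A$ by $\Sigma$ in \eqref{eq:oneA}. Since $\mathcal D$ injects into $\prod_{v\in S\cup\{\infty\}}\Q_v^\times/\Q_v^{\times2}$, we obtain
\begin{align*}
\sum_{A\in\mathcal A}\ \prod_{v\in\Sigma\cup\{\infty\}}m_v(A)
&\le\sum_{d\in\mathcal D}\ \prod_{v\in\Sigma\cup\{\infty\}}m_v[d]
\ \le\ \sum_{d\in\mathcal D}\ \prod_{v\in S\cup\{\infty\}}m_v[d]\\
&\le\prod_{v\in S\cup\{\infty\}}2\int_{\Omega_v}\#\cZ_v(f)\,2^{-t_v(f)}\,d\mu_v.
\end{align*}
By \eqref{eq:sizes}, the integrand at $\infty$ is $2^{-r_2}$. By \eqref{eq:sizes} and Lemma \ref{lem:factors}, each odd $p\in S$ contributes a factor of at most $2n+2$. Letting $\eta\to0$ completes the proof.
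\end{proof}

\section{The $2$-adic logarithm on a linear subspace}\label{sec:local}

In this section, we construct a small set $\cZ(f)$ that contains the $2$-adic class of every $2$-power root of every nonzero element of a given subspace.

\subsection{Logarithms and directions}\label{sec:log}

Let $R$ be a product of $s$ unramified extensions of $\Z_2$, of total rank $d$, and let $E=R\otimes\Q_2$. Then $E^\times$ is the direct product of three subgroups: the powers of $2$ in each factor, the roots of unity of odd order, and $1+2R$. Let $\psi:E^\times\to R$ be the homomorphism that vanishes on the first two and equals $\frac12\log$ on the third. The power series for the logarithm gives, for $z\in R$,
\begin{align}
\psi(1+2z)&\equiv z+z^2\pmod{2R},\label{eq:log1}\\
\psi(1+2^az)&\equiv2^{a-1}z\pmod{2^aR}\qquad(a\ge2).\label{eq:log2}
\end{align}

Let $M=R/\Z_2$, a free $\Z_2$-module of rank $d-1$. Then $\psi$ induces homomorphisms
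\[
\lambda:E^\times/\Q_2^\times\to M,\qquad \bar\lambda:E^\times/E^{\times2}\to M/2M.
\]
The additive map $z\mapsto z+z^2$ on $R/2R$ has a kernel of order $2^s$. So \eqref{eq:log1} gives
\begin{equation}\label{eq:image}
\#\operatorname{im}\bar\lambda\ge2^{d-s-1}.
\end{equation}

A nonzero $u\in M$ can be written as $2^\nu u_0$ with $u_0\notin2M$. We call $\nu$ its \emph{valuation}, and we call the class $[u]\in M/2M$ of $u_0$ its \emph{direction}. We give $0$ the valuation $\infty$ and the direction $0$. The map $u\mapsto[\lambda(u)]$ is the analogue of the map $\rho\log$ in \cite{PS}. Since $M$ is torsion-free,
\begin{equation}\label{eq:roots}
\gamma^{2^j}\in u\,\Q_2^\times\quad\Longrightarrow\quad\bar\lambda(\gamma)\in\{0,[\lambda(u)]\}.
\end{equation}

\subsection{The number of directions}

Let $W\subset\Q[x]$ be a space of polynomials of degree less than $n$, of dimension $m\ge1$. Put $W_2=(W\otimes\Q_2)\cap\Z_2[x]$. Its reduction $\overline W\subset\F_2[x]$ also has dimension $m$.

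For $f\in U(\Z_2)$, let $\bar f_1$ be the product of the irreducible factors that occur exactly once in the reduction $\bar f$. Define
\[
e(f)=n-\deg\bar f_1,\qquad D(f)=\sum_{0\ne w\in\overline W}2^{\deg\gcd(w,\bar f)}.
\]
Both depend only on $\bar f$. Let $\mathcal U\subset U(\Z_2)$ be the compact open set on which
\begin{equation}\label{eq:hyp}
4D(f)^2<2^{n-e(f)}.
\end{equation}

\begin{theorem}\label{thm:local}
There are a closed set $\mathcal E\subset\mathcal U$ of measure $0$, containing the inseparable polynomials of $\mathcal U$, and a locally constant family $\cZ(f)\subset\cH_2(f)$ on $\mathcal U\setminus\mathcal E$, with the following properties.
\begin{itemize}
\item[{\rm(a)}] If $\gamma\in L_f^\times$ and $\gamma^{2^j}=h(\theta)$ for some $j\ge0$ and $h\in W\otimes\Q_2$, then the class of $\gamma$ lies in $\cZ(f)$.
\item[{\rm(b)}] $\#\cZ(f)\,2^{-t_2(f)}\le2^{m+3t_2(f)+e(f)+3}D(f)$.
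\end{itemize}
\end{theorem}

\begin{proof}
Let $f\in\mathcal U$ be separable, and abbreviate $t=t_2(f)$, $e=e(f)$ and $D=D(f)$.

\medskip\noindent\emph{Step 1: choice of an unramified factor.}
Fix a nonzero $w\in\overline W$, and put $\bar g=\bar f_1/\gcd(\bar f_1,w)$ and $d=\deg\bar g$. By \eqref{eq:hyp},
\begin{equation}\label{eq:d}
2^d\ge2^{n-e-\deg\gcd(w,\bar f)}\ge2^{n-e}/D>4D.
\end{equation}
Since $D\ge2^{m-1}$, we get $d\ge m+2$. Since $2^d>D$, no nonzero element of $\overline W$ is divisible by $\bar g$.

By Hensel's lemma, $\bar g$ lifts to a unique monic factor $g$ of $f$. The ring $R=\Z_2[x]/(g)$ is a product of $s\le t$ unramified extensions of $\Z_2$, and $R\otimes\Q_2$ is a direct factor of $L_f$. So \S\ref{sec:log} gives a module $M$, a map $\lambda$, and a homomorphism $\bar\lambda_w:\cH_2(f)\to M/2M$. The space $\overline W$ injects into $R/2R$, and $w$ maps to a unit. Let $P$ be the image of $w^{-1}\overline W$ in $M/2M$. It has dimension $m-1$.

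Let $\mathcal C_w$ be the set of $h\in W_2$ that reduce to $w$. We view its elements as units of $R$, and we put
\[
Y_w=P\cup\{[\lambda(h)]:h\in\mathcal C_w\}.
\]
The set $\mathcal C_w$ is the union of $2^m$ cosets of $4W_2$, which we call \emph{discs}.

\medskip\noindent\emph{Step 2: the directions on one disc.}
We claim that
\begin{equation}\label{eq:secant}
[\lambda(h')-\lambda(h)]\in P\quad\text{whenever $h$ and $h'$ lie in the same disc}.
\end{equation}
Write $W_2=\Z_2h\oplus W'$. Then $h'=c(h+h_1)$ with $c\in1+4\Z_2$ and $h_1\in4W'$. If $h_1=0$, the claim is clear. Otherwise $h_1=2^ah_2$ with $a\ge2$ and $h_2\in W'\setminus2W'$. The reduction of $h_2$ is neither $0$ nor $w$. By the injectivity in Step 1, $z=h_2/h\in R$ has nonzero image in $M/2M$. By \eqref{eq:log2}, this image is the direction of $\lambda(h')-\lambda(h)=\lambda(1+2^az)$. It lies in $P$, which proves \eqref{eq:secant}.

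A disc is compact, so it contains an element $h_*$ at which the valuation of $\lambda$ is largest. Let $h$ be an element of the disc for which $\lambda(h)$ has finite valuation $\nu$. In the sum
\[
\lambda(h)=\lambda(h_*)+\bigl(\lambda(h)-\lambda(h_*)\bigr),
\]
both terms are divisible by $2^\nu$. After division by $2^\nu$, each reduces to $0$ or to its own direction. Hence $[\lambda(h)]\in P+\F_2[\lambda(h_*)]$. So one disc gives at most $2^m$ directions.

\medskip\noindent\emph{Step 3: most discs give a single direction.}
Fix $h_0\in\mathcal C_w$. For $h_1\in W_2$, formula \eqref{eq:log1} gives
\[
\bar\lambda(h_0+2h_1)=\bar\lambda(h_0)+z+z^2,\qquad z=\bar h_1/w\in R/2R.
\]
So $\bar\lambda$ is constant on each disc, and distinct discs correspond to distinct $z$. The additive map $z\mapsto z+z^2$ from $R/2R$ to $M/2M$ has a kernel of order at most $2^{s+1}$. Hence $\bar\lambda$ vanishes on at most $2^{s+1}$ discs. On any other disc, the direction is the constant value of $\bar\lambda$. Together with Step 2, this yields
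\begin{equation}\label{eq:Y}
\#Y_w\le2^{m-1}+2^m+2^{s+1}\cdot2^m\le2^{m+s+2}.
\end{equation}

\medskip\noindent\emph{Step 4: the set $\cZ(f)$.}
Define
\[
\cZ(f)=\bigcup_{0\ne w\in\overline W}\bar\lambda_w^{-1}(Y_w).
\]
Every nonzero element of $W\otimes\Q_2$ is a scalar multiple of an element of some $\mathcal C_w$, and $0\in Y_w$. So (a) follows from \eqref{eq:roots}. By \eqref{eq:image}, \eqref{eq:d} and \eqref{eq:Y}, the fraction of $\cH_2(f)$ that lies in $\bar\lambda_w^{-1}(Y_w)$ is at most
\[
2^{m+2s+3-d}\le2^{m+2t+3+e-n}\cdot2^{\deg\gcd(w,\bar f)}.
\]
Summing over $w$ and using $\#\cH_2(f)=2^{n+2t}$ gives (b).

\medskip\noindent\emph{Step 5: local constancy.}
Fix $\bar f$ and $w$. Suppose that $\lambda(h)=0$ for some nonconstant $h\in\mathcal C_w$. In $R$, write $h=\zeta u$, where $\zeta$ has odd order and $u\in1+2R$. Then $\log u^2\in4\Z_2$. Since the logarithm is injective on $1+4R$, we get $u^2\in1+4\Z_2$. Put $q=\#(R/2R)^\times$, which depends only on $\bar g$. Then $g$ divides the nonzero polynomial $h^{2q}-c$ for some scalar $c$.

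Consider the variety of triples $(h,c,g)$ in which $h\in W$ is nonconstant and $g$ is a monic divisor of $h^{2q}-c$ of degree $d$. It has dimension at most $m+1$, because $(h,c)$ leaves finitely many choices for $g$. As $m+1<d$, the possible $g$ lie in a proper Zariski closed subset of the space of monic polynomials of degree $d$. The map $f\mapsto(g,f/g)$ is an analytic isomorphism from the residue class of $\bar f$ onto a product of two residue classes. So the corresponding $f$ lie in a closed set of measure $0$. Let $\mathcal E$ be the union of these sets, over the finitely many pairs $(\bar f,w)$, together with the locus $\Delta=0$ in $\mathcal U$.

Now let $f$ vary near $f_0\in\mathcal U\setminus\mathcal E$. Under the identification of $L_f$ with $L_{f_0}$, the objects $R$, $M$, $\lambda$ and $P$ are fixed, while $h(\theta)$ varies continuously with $(f,h)$. If a disc contains a constant polynomial, then all its directions lie in $P$, by \eqref{eq:secant}. On any other disc, $\lambda(h(\theta))$ does not vanish when $f=f_0$. By compactness, its direction at each point of the disc is independent of $f$ in a neighbourhood of $f_0$. Thus each $Y_w$, and hence $\cZ(f)$, is constant near $f_0$.
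\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{The local behaviour of a typical polynomial}

We keep the notation of Section \ref{sec:local}.

\begin{lemma}\label{lem:typical}
Fix $\delta>0$. There are constants $c_1,C_1>0$, depending only on $\delta$, such that each of the inequalities
\begin{equation}\label{eq:typical}
r_1(f)\le\delta n,\qquad t_2(f)\le\delta n,\qquad e(f)\le\delta n,\qquad D(f)\le2^{m+\delta n}
\end{equation}
fails on a set of measure at most $C_1e^{-c_1n}$. Here the measure is $\mu_\infty$ for the first inequality and $\mu_2$ for the others.
\end{lemma}

\begin{proof}
The theorem of Erd\H os and Tur\'an \cite{ET} states that, if $a_n\ne0$, the number of roots of $f$ in a sector of angle $\vartheta$ differs from $\vartheta n/2\pi$ by at most
\[
16\sqrt{n\log\frac{1+|a_1|+\cdots+|a_n|}{\sqrt{|a_n|}}}.
\]
Apply this to arbitrarily thin sectors around the two real half-lines. If $f\in B$ and $r_1(f)>\delta n$, we find that $|a_n|\le(n+1)^2e^{-\delta^2n/512}$. This settles the first inequality.

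By Lemma \ref{lem:factors}, the second inequality fails on a set of measure at most $(n+1)2^{-\delta n}$.

If $e(f)>\delta n$, then $\bar f$ is divisible by the square of a monic polynomial of some degree $i>\delta n/3$. For a given $i$, this has probability at most $2^i\cdot2^{-2i}$. The total is at most $2^{1-\delta n/3}$.

Finally, a polynomial $b\in\F_2[x]$ of degree less than $n$ divides $\bar f$ with probability $2^{-\deg b}$. So the mean of $2^{\deg\gcd(w,\bar f)}$ is at most the number of divisors of $w$. By the divisor bound in $\F_2[x]$, this number is $O_\delta(2^{\delta n/2})$. Hence $D(f)$ has mean $O_\delta(2^{m+\delta n/2})$, and Markov's inequality completes the proof.
\end{proof}

\subsection{The density of equations with a nontrivial solution}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We may assume that $m=\dim W\ge1$. By enlarging $C$, we may also assume that $n\ge10$. Put $\delta=\varepsilon/6$ and $S'=S\cup\{2\}$. The last two inequalities in \eqref{eq:typical} imply \eqref{eq:hyp}, because
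\[
2+2m+3\delta n<2+n/2<n.
\]

Let $\Omega_\infty$ be the set of separable $f\in B$ with $r_1(f)\le\delta n$. Let $\Omega_2$ be the set of $f\in\mathcal U\setminus\mathcal E$ that satisfy the other three inequalities in \eqref{eq:typical}. These sets are open, and their boundaries have measure $0$. By Lemma \ref{lem:typical} and Proposition \ref{prop:tail}, after discarding an exponentially small proportion of the polynomials of height less than $X$, we may assume that $f$ is generic, $f_X\in\Omega_\infty$ and $f\in\Omega_2$.

Suppose that $h\in W$ is nonconstant and $h(\theta)$ is an $S$-unit. Since $\deg h<n$, we have $h(\theta)\notin\Q$. By Proposition \ref{prop:root}, $h(\theta)$ is a rational multiple of $\gamma^{2^j}$, where the class of $\gamma$ in $\Sel_{S'}(f)$ is not distinguished. By Theorem \ref{thm:local}(a), the image of this class lies in $\cZ(f)$. So $f$ is counted by Theorem \ref{thm:count}, applied to $S'$.

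On $\Omega_\infty$ we have $r_2\ge(1-\delta)n/2$. On $\Omega_2$, Theorem \ref{thm:local}(b) gives
\[
\#\cZ(f)\,2^{-t_2(f)}\le2^{2m+5\delta n+3}.
\]
The upper density of these $f$ is therefore at most
\[
64\,(2n+2)^{\#S}\,2^{2m-n/2+11\delta n/2}\le64\,(2n+2)^{\#S}\,2^{-13\varepsilon n/12}.
\]
For $n\ge10$, the hypothesis on $S$ gives $(2n+2)^{\#S}\le2^{\varepsilon n}$. The density is thus at most $64\cdot2^{-\varepsilon n/12}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:thue}]
We may assume $\varepsilon<1/4$. Let $W$ be the space of polynomials of degree at most $(1/4-\varepsilon)n$. For large $n$, Theorem \ref{thm:general} applies to $W$ and to any fixed $S$, with $\varepsilon/2$ in place of $\varepsilon$. A solution of \eqref{eq:norm} gives a unit $h(\theta)$ with $h\in W$. So Theorem \ref{thm:main} is the case $S=\emptyset$.

For the corollary, put $h(x)=\Nm_{K/\Q}(a-bx)\in W$. Its coefficients are $S$-integers, and
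\[
\Nm_{L/\Q}h(\theta)=\Nm_{K/\Q}F(a,b)
\]
is an $S$-unit. Hence $h(\theta)$ is an $S$-unit, and $h$ is constant. The coefficient of $x^{[K:\Q]}$ in $h$ is $\pm\Nm_{K/\Q}(b)$, so $b=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sparse}]
Let $c$ and $C$ be the constants of Theorem \ref{thm:general} for $\varepsilon=1/8$. Choose $0<\kappa\le1/8$ so small that $\binom n{\lfloor\kappa n\rfloor}\le e^{cn/2}$ for all $n$. Apply that theorem, with $S=\emptyset$, to each space spanned by $\lfloor\kappa n\rfloor$ of the monomials $1,x,\ldots,x^{n-1}$. The union of the exceptional sets has upper density at most $Ce^{-cn/2}$.
\end{proof}

\section{A positive proportion of equations in nearly $n/2$ variables have only trivial solutions}\label{sec:half}

For a typical $f$, the bound of Theorem \ref{thm:local}(b) is roughly $4^m$. There are about $2^m$ reductions $w$, and each has its own subspace $P$. If $\theta$ is divisible by $4$, then a unit $h(\theta)$ with $h\in\Z[x]$ is congruent to a scalar modulo $4$, and a single subspace suffices. This doubles the range of $k$.

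\begin{proof}[Proof of Theorem \ref{thm:half}]
Let $\Omega_\infty$ be the set of separable $f\in B$ with $r_2(f)=\lfloor n/2\rfloor$. Let
\[
\Omega_2=\{4^nf_0(x/4):f_0\in U(\Z_2)\text{ is irreducible modulo }2\}.
\]
Both sets are open and nonempty, with boundaries of measure $0$. Put $\mu=\mu_\infty(\Omega_\infty)\mu_2(\Omega_2)>0$.

For $f\in\Omega_2$, the algebra $\Q_2[x]/(f)$ is an unramified field with ring of integers $R=\Z_2[\theta_0]$, where $\theta_0=\theta/4$. We apply \S\ref{sec:log} with $s=1$ and $d=n$. Let $P\subset M/2M$ be the span of the images of $\theta_0,\ldots,\theta_0^k$, and put $\cZ(f)=\bar\lambda^{-1}(P)$. This family is locally constant. By \eqref{eq:sizes} and \eqref{eq:image},
\[
\#\cZ(f)\le2^{n+2}\cdot\frac{2^k}{2^{n-2}}=2^{k+4}.
\]

Suppose that $f\in\Omega_2\cap U(\Z)$ is generic, and that a nonconstant $h\in\Z[x]$ of degree at most $k$ gives a solution of \eqref{eq:norm}. Then $h(\theta)$ is a unit congruent to $h(0)$ modulo $4R$, so $h(0)$ is odd. Hence
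\[
h(\theta)/h(0)=1+2^az,
\]
where $a\ge2$ and $z$ is a $\Z_2$-linear combination of $\theta_0,\ldots,\theta_0^k$ with at least one odd coefficient. By \eqref{eq:log2}, the direction of $\lambda(h(\theta))$ is the image of $z$, which lies in $P$. Proposition \ref{prop:root} and \eqref{eq:roots} now give a non-distinguished class in $\Sel_{\{2\}}(f)$ with image in $\cZ(f)$.

By Theorem \ref{thm:count}, the generic $f$ that satisfy our two local conditions and admit a nontrivial solution have upper density at most
\[
8\cdot2^{-\lfloor n/2\rfloor}\cdot2^{k+3}\,\mu\le\mu/2.
\]
By Proposition \ref{prop:tail}, the non-generic $f$ that satisfy these conditions have upper density at most $\mu\sum_{p\ge3}p^{-8}<\mu/4$. Therefore \eqref{eq:norm} has only trivial solutions for a set of $f$ of lower density at least $\mu/4$.
\end{proof}

\end{document}
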